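\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar{\partial}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fix}{\mathrm{Fix}}

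\begin{document}
\title{Deformations of twisted $(p,0)$-forms and of special manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Holomorphic $p$-forms on a compact K\"ahler manifold extend to all small deformations. Campana conjectured that Bogomolov sheaves are equally stable, so that specialness would be a deformation invariant. We show that the answer depends on a divisibility condition. Running the power series method of Wan--Xia in the twisted de Rham complex of a fibration, we prove that a fibration of general type stays of general type under its small deformations, provided the fixed part of its Bogomolov sheaf is integral in a suitable sense. We then show that this condition cannot be dropped: there is a smooth projective family of simply connected threefolds in which $X_t$ is special for every $t\neq0$ and $X_0$ is not. Hence the conjecture fails in every dimension at least three.
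\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Rank one subsheaves of $\Omega^p_X$ govern Campana's classification of compact K\"ahler manifolds. By a theorem of Bogomolov \cite{Bog78}, an invertible subsheaf $L\subset\Omega_X^p$ satisfies $\kappa(L)\leq p$. If $p\geq1$ and equality holds, $L$ is called a \emph{Bogomolov sheaf}, and $X$ is called \emph{special} if it has no such sheaf. Rationally connected manifolds and manifolds of Kodaira dimension zero are special. Every $X$ has a canonical fibration, the \emph{core}, with special general fiber and with orbifold base of general type \cite{Cam04}. The core is constant exactly when $X$ is special.

Campana conjectured that these notions are stable under deformation (see \cite{Cam04,Cam11}). The first part of his conjecture predicts a positive answer to the following
\begin{question}\label{que-campana}
Let $\pi:\cX\to\Delta$ be a complex analytic family of compact K\"ahler manifolds. If one fiber is special, are all fibers special?
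\end{question}
The answer is yes for curves and surfaces, where specialness is determined by the Kodaira dimension and the fundamental group \cite[\S3]{Cam04}. In higher dimension there is further evidence. Bogomolov sheaves of top degree are stable by the invariance of plurigenera, due to Siu \cite{Siu02} for projective families and recently extended to K\"ahler families \cite{LPWZ26,HL26}. Fibrations over hyperbolic orbifold curves are stable when the multiplicity of a fiber is taken to be the greatest common divisor of the multiplicities of its components, because they are then detected by $\pi_1$ \cite{Cat03}.

A section of $L^{\otimes m}$ is an $m$-valued holomorphic $p$-form. Question \ref{que-campana} is therefore a problem about deformations of $(p,0)$-forms. For single-valued forms, Wan and Xia obtained the following criterion in terms of the Fr\"olicher differentials $d_r$ and the Hodge filtration $F^\bullet$.
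\begin{theorem}[\cite{WX23}]\label{thm-WX}
The deformations of $(p,q)$-forms on a compact complex manifold $X$ are unobstructed if $d_r^{p,q}=0$ for all $r\geq1$ and
\begin{equation}\label{eq-WX}
F^pA^{p+q+1}(X)\cap dA^{p+q}(X)=dF^pA^{p+q}(X).
\end{equation}
\end{theorem}
The forms occurring in a Bogomolov sheaf satisfy an extra constraint. Let $f:X\to B$ be a fibration with $\dim B=p$, and let $L_f\subset\Omega_X^p$ be the invertible sheaf of forms $\alpha$ with $f^*du\wedge\alpha=0$ for all local functions $u$ on $B$. One says that $f$ is \emph{of general type} if $L_f$ is a Bogomolov sheaf. Up to bimeromorphic modification and saturation, all Bogomolov sheaves arise in this way. So the heart of Question \ref{que-campana} is the following
\begin{question}\label{que-fibration}
Which sections of $L_f^{\otimes m}$ extend when $f$ is deformed? In particular, when does a fibration of general type remain of general type?
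\end{question}
We adapt the proof of Theorem \ref{thm-WX} to obtain a sufficient condition. It leaves room for one specific failure, and we show that this failure occurs.

\subsection{Main results}
\subsubsection{Unobstructed deformations of twisted $(p,0)$-forms}
\begin{theorem}[=Theorem \ref{thm-first}]\label{thm-first-0}
Let $f:X\to B$ be a fibration from a projective manifold onto a normal projective variety of dimension $p\geq1$. Let $H$ be a line bundle on $B$, and let $s:f^*H\to L_f^{\otimes m}$ be a nonzero homomorphism with zero divisor $Z$. Assume that
\begin{itemize}
\item[(i)] $Z=mN$ for an integral divisor $N$;
\item[(ii)] $f_*\cO_X(N)=\cO_B$.
\end{itemize}
Then the pair $(H,s)$ extends along every small deformation $\{f_t:X_t\to B_t\}$ of $f$. If $H$ is ample, then $f_t$ is of general type and $X_t$ is not special for all small $t$.
\end{theorem}
The base may be singular, and the fibers $X_t$ are not assumed projective. If $R^1f_*\cO_X=0$, every small deformation of $X$ carries a deformation of $f$ \cite[Prop.\,11.4]{KM92}. In that case, for ample $H$, the theorem shows that no small deformation of $X$ is special.

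\subsubsection{Failure of the deformation invariance of specialness}
\begin{theorem}[=Theorem \ref{thm-second}]\label{thm-second-0}
There is a smooth projective family $\pi:\cX\to\Delta$ of simply connected threefolds, with fibrations $f_t:X_t\to\PP^1$, such that
\begin{enumerate}
\item $f_0$ is of general type, so $X_0$ is not special;
\item $X_t$ is special for every $t\neq0$.
\end{enumerate}
\end{theorem}
In this family all hypotheses of Theorem \ref{thm-first-0} hold except the divisibility in (i); see Example \ref{ex-sharp}. Taking products, we get the complete answer to Question \ref{que-campana}.
\begin{corollary}[=Corollary \ref{coro-alldim}]
Specialness of compact K\"ahler manifolds of dimension $n$ is a deformation invariant if and only if $n\leq2$. For every $n\geq3$, neither specialness nor the dimension of the core is constant in smooth projective families.
\end{corollary}

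\subsection{Related works in the literature and ideas of proof}
We know of no earlier counterexample to Question \ref{que-campana}. When $B$ is a curve, the conclusion of Theorem \ref{thm-first-0} about specialness is known by topological methods \cite{Cat03}. When $p=\dim X$, the theorem is close to Levine's extension theorem for pluricanonical forms \cite{Lev83}. The following points describe our arguments and their origins.
\begin{itemize}
\item Iteration process: we follow \cite{WX23}. One extends a closed element of a filtered complex order by order. The obstruction is automatically exact, since the deformed differential is conjugate to the original one, and strictness as in \eqref{eq-WX} moves a primitive back into the filtration. The conjugation goes back to Clemens \cite{Cle05}, Fiorenza--Manetti \cite{FM06} and Liu--Rao--Yang \cite{LRY15}.
\item Extension equation: to preserve the constraint $f^*du\wedge\alpha=0$, we replace $d$ by $d+\sum_i\xi_i\,df_i\wedge$, with formal variables $\xi_i$. Deforming $f$ then also amounts to a conjugation, and the analogue of \eqref{eq-WX} is Saito's strictness theorem \cite{Sai88}. With one variable, this complex was studied by Barannikov--Kontsevich and Sabbah \cite{Sab99}, and used in deformation theory in \cite{KKP17}.
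\item Locating the failure: under (i), the $m$-th root of $s$ lives on an \'etale cover. Without (i) it lives on a branched cover, where being holomorphic is weaker than being holomorphic on $X$. The simplest dangerous case is a component of multiplicity $3$ in a fiber whose other components have even multiplicity. Our example is built around this case. Its verification is direct and does not rely on Theorem \ref{thm-first-0}.
\item Multiple fibers: fibers that are nowhere reduced but not divisible were studied by Campana \cite{Cam05}, and more recently in \cite{BCJW24}. Turning a boundary divisor on a surface into multiple fibers of an elliptic threefold is an idea of Bogomolov--Tschinkel \cite{BT04}. We realize it with bidouble covers \cite{Cat84}. The new point is a smooth family in which the smallest multiplicity of a fiber drops from $2$ to $1$.
\end{itemize}
We do not decide the variant of Question \ref{que-campana} in which specialness is defined using greatest common divisors.

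\subsection{Conventions and notations}
\begin{enumerate}
\item $\Delta\subset\C$ is a disc with coordinate $t$, which we shrink freely. For a space or divisor $\mathcal Z$ over $\Delta$, the fiber is written $Z_t$, or $Z$ when $t$ is understood.
\item A \emph{fibration} is a proper surjective holomorphic map with connected fibers. A \emph{deformation} of $f:X\to B$ is a holomorphic map $\ff:\cX\to\cB$ over $\Delta$ with central fiber $f$, where $\cX\to\Delta$ is a complex analytic family and $\cB\to\Delta$ is proper and flat.
\item For a Beltrami differential $\phi$, we write $i_\phi$ for the contraction and set $\pb_\phi=\pb-(i_\phi\p-\p i_\phi)$.
\end{enumerate}

\section{Bogomolov sheaves and the twisted de Rham complex}
\subsection{Bogomolov sheaves and multiple fibers}
We use Bogomolov's theorem in the following form.
\begin{theorem}[\cite{Bog78}, see also {\cite[\S2]{Cam04}}]\label{thm-Bog}
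Let $X$ be a compact K\"ahler manifold and $L\subset\Omega^p_X$ an invertible subsheaf. Then $\kappa(L)\leq p$. If $\kappa(L)=p\geq1$, there are $m\geq1$ and $s_0,\dots,s_p\in H^0(X,L^{\otimes m})$ such that $d(s_1/s_0)\wedge\dots\wedge d(s_p/s_0)$ spans $L$ at a general point.
\end{theorem}
For a fibration $f:X\to B$, the sheaf $L_f$ is saturated of rank one in $\Omega^p_X$, hence invertible. Suppose that $B$ is a curve with local coordinate $x$ at $c$, and write $f^*c=\sum_j n_jX_j$. At a general point of $X_j$ we have $x=z^{n_j}$ for a local equation $z$ of $X_j$. Thus
\begin{equation}\label{eq-orders}
\mathrm{ord}_{X_j}f^*(dx)=n_j-1,\qquad \mathrm{ord}_{X_j}f^*\big(dx^2/x\big)=n_j-2,
\end{equation}
as meromorphic sections of $L_f$ and $L_f^{\otimes2}$.

\subsection{The twisted de Rham complex}\label{subsec-twisted}
Let $g=(g_1,\dots,g_\ell):Y\to U$ be a projective morphism from a complex manifold to an open subset of $\C^\ell$, and let $b\in U$. Denote by $A_b^{r,s}$ the space of germs along $g^{-1}(b)$ of smooth $(r,s)$-forms. With commuting variables $\xi_1,\dots,\xi_\ell$ of degree zero, set
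\[
K^k=\bigoplus_{r+s=k}A_b^{r,s}[\xi_1,\dots,\xi_\ell],\qquad \nabla=d+\sum_i\xi_i\,dg_i\wedge .
\]
Then $\nabla^2=0$, and $\nabla$ preserves the filtration
\[
F^jK^k=\bigoplus_{\substack{r+s=k\\ r-|I|\geq j}}A_b^{r,s}\,\xi^I .
\]
Note that $F^pK^p=A^{p,0}_b$. An element $\theta$ of this space is $\nabla$-closed if and only if it is a closed holomorphic form with $dg_i\wedge\theta=0$ for all $i$. The substitute for \eqref{eq-WX} is the following consequence of Saito's theorem, explained in Appendix \ref{appendix}.
\begin{proposition}\label{prop-strict}
For all $j$ and $k$, we have $F^jK^{k+1}\cap\nabla K^k=\nabla F^jK^k$.
\end{proposition}

\subsection{The deformed twisted complex}\label{subsec-deformed}
Let $\phi(t)$ be an integrable Beltrami differential near $g^{-1}(b)$, holomorphic in $t$, with $\phi(0)=0$. Let $g_i(t)$ be smooth functions, holomorphic in $t$, with $g_i(0)=g_i$ and $\pb_{\phi(t)}g_i(t)=0$. Define an automorphism of $K^\bullet[[t]]$ by
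\[
\Phi=\exp\Big(\sum_i\xi_i\big(g_i(t)-g_i\big)\Big)\,e^{i_{\phi(t)}} .
\]
It is congruent to the identity modulo $t$.
\begin{lemma}\label{lem-conj}
The operator $\nabla_t:=\Phi^{-1}\nabla\Phi$ is given by
\[
\nabla_t=\p+\pb_{\phi(t)}+\sum_i\xi_i\,\p g_i(t)\wedge .
\]
In particular, $\nabla_t$ preserves the filtration $F^\bullet$.
\end{lemma}
\begin{proof}
Conjugation by the first factor of $\Phi$ turns $\nabla$ into $d+\sum_i\xi_i\,dg_i(t)\wedge$. For integrable $\phi$ one has $e^{-i_\phi}de^{i_\phi}=\p+\pb_\phi$, see \cite{LRY15}. Finally, $e^{i_\phi}$ is an automorphism of the algebra of forms, and
\[
e^{-i_{\phi(t)}}dg_i(t)=\p g_i(t)+\pb_{\phi(t)}g_i(t)=\p g_i(t).\qedhere
\]
\end{proof}

\section{Unobstructed deformations of twisted $(p,0)$-forms}
Let $\ff:\cX\to\cB$ be a deformation of $f:X\to B$, with $X$ projective. Fix a smooth trivialization $\cX\cong X\times\Delta$ in which the discs $\{x\}\times\Delta$ are holomorphic \cite[Prop.\,9.5]{Voi02}. The complex structures of the fibers are then given by a Beltrami differential $\phi(t)$ holomorphic in $t$.

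Let $b\in B$, and let $Y$ be a finite \'etale cover of a neighborhood of $f^{-1}(b)$ in $X$. The trivialization extends it to a finite \'etale cover $\cY\to\ff^{-1}(\mathcal V)$, for a small neighborhood $\mathcal V$ of $b$ in $\cB$. Write $\fg:\cY\to\mathcal V$ for the composite. Embed $\mathcal V$ as a closed subspace of $U\times\Delta$ over $\Delta$, with $U\subset\C^\ell$ open. The coordinates of $\C^\ell$ pull back to functions $g_i(t)$, and we are in the situation of \S\ref{subsec-twisted} and \S\ref{subsec-deformed}.

\subsection{The obstruction equation}
Given a $\nabla$-closed form $\theta_0\in F^pK^p$, we look for $\theta(t)=\sum_k\theta_kt^k$ with
\begin{equation}\label{eq-extension}
\nabla_t\theta(t)=0,\qquad \theta_k\in F^pK^p .
\end{equation}
\begin{lemma}\label{lem-formal}
Equation \eqref{eq-extension} has a formal solution.
\end{lemma}
\begin{proof}
Suppose that $\theta=\theta_0+\dots+\theta_kt^k$ satisfies
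\[
\nabla_t\theta=t^{k+1}o+O(t^{k+2}).
\]
By Lemma \ref{lem-conj}, $o\in F^pK^{p+1}$. On the other hand,
\[
\nabla(\Phi\theta)=\Phi\nabla_t\theta=t^{k+1}o+O(t^{k+2}).
\]
So $o=\nabla\gamma$, where $\gamma\in K^p$ is the coefficient of $t^{k+1}$ in $\Phi\theta$. By Proposition \ref{prop-strict}, $o=-\nabla\theta_{k+1}$ for some $\theta_{k+1}\in F^pK^p$. Then $\theta+\theta_{k+1}t^{k+1}$ solves \eqref{eq-extension} modulo $t^{k+2}$.
\end{proof}

\subsection{From formal to convergent solutions}
Consider the complex of coherent sheaves on $\cY$, in degrees $0$ and $1$,
\[
\mathcal C=\Big[\Omega^p_{\cY/\Delta}\longrightarrow\big(\Omega^{p+1}_{\cY/\Delta}\big)^{\oplus\ell}\Big],\qquad \alpha\longmapsto\big(dg_i(t)\wedge\alpha\big)_i .
\]
Its differential is $\cO_\cY$-linear, so the sheaves $\mathbb R^k\fg_*\mathcal C$ are coherent by Grauert's theorem.
\begin{proposition}\label{prop-extension}
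Every $\nabla$-closed $\theta_0\in F^pK^p$ is the restriction of an element $\Theta\in(\mathbb R^0\fg_*\mathcal C)_b$.
\end{proposition}
\begin{proof}
Fix $k$, let $\theta$ solve \eqref{eq-extension} modulo $t^{k+1}$, and put $\alpha=e^{i_{\phi(t)}}\theta$. Separating the powers of $\xi$ in $\nabla(\Phi\theta)\equiv0$, we get
\[
d\alpha\equiv0,\qquad dg_i(t)\wedge\alpha\equiv0\pmod{t^{k+1}} .
\]
If $z^j(t)$ are local holomorphic coordinates on the fibers of $\cY\to\Delta$, then $dz^j(t)=e^{i_{\phi(t)}}\p z^j(t)$. Hence $\alpha=\sum_{|J|=p}a_J\,dz^J(t)$, and $d\alpha\equiv0$ gives $\pb_{\phi(t)}a_J\equiv0$. This says that the $a_J$ are sections of $\cO_\cY/t^{k+1}$. Thus $\alpha\in\mathbb R^0\fg_*(\mathcal C/t^{k+1})_b$ lifts $\theta_0$.

Let $\delta_k:\mathbb R^0\fg_*(\mathcal C/t^{k})\to\mathbb R^1\fg_*\mathcal C$ be the connecting map of
\[
0\longrightarrow\mathcal C\xrightarrow{\ t^k\ }\mathcal C\longrightarrow\mathcal C/t^k\longrightarrow0 .
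\]
Then $\delta_1(\theta_0)=t^k\delta_{k+1}(\alpha)$. As $k$ is arbitrary, Krull's intersection theorem for the finite $\cO_{\cB,b}$-module $(\mathbb R^1\fg_*\mathcal C)_b$ gives $\delta_1(\theta_0)=0$.
\end{proof}

\subsection{The first main theorem}
\begin{theorem}\label{thm-first}
Let $f,H,s,N$ be as in Theorem \ref{thm-first-0}, satisfying \textup{(i)} and \textup{(ii)}, and let $\ff:\cX\to\cB$ be a deformation of $f$. After shrinking $\Delta$:
\begin{enumerate}
\item $(H,s)$ extends to a line bundle $\mathcal H$ on $\cB$ and a homomorphism $\ff^*\mathcal H\to\Sym^m\Omega^p_{\cX/\Delta}$. On each $X_t$ the latter is nonzero and factors through $L_{f_t}^{\otimes m}$.
\item If $H$ is ample, then $L_{f_t}$ is a Bogomolov sheaf for every $t$.
\end{enumerate}
\end{theorem}
\begin{proof}
Set $P=L_f(-N)$. By (i), $s$ is an isomorphism $f^*H\cong P^{\otimes m}$.

{\bf Step 1: local extension.} Let $b\in B$, and choose a generator $\eta$ of $H$ near $b$. The $m$-th roots of $f^*\eta$ in $P$ form an \'etale $\mu_m$-cover $Y$ of a neighborhood of $f^{-1}(b)$. Through $P\subset\Omega_X^p$, the tautological root is a holomorphic $p$-form $\theta_0$ on $Y$. It is an eigenform for a character $\chi$ of $\mu_m$, and it satisfies $\theta_0^m=s(\eta)$ and $dg_i\wedge\theta_0=0$.

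Over the open set where $B$ and $f$ are smooth, $\theta_0$ is a holomorphic function times the pullback of a local volume form on $B$. This function is locally constant on the compact fibers, so $d\theta_0=0$. Proposition \ref{prop-extension} now gives an extension $\Theta$. Replacing it by its $\chi$-component, we may assume that it is a section of the $\chi$-eigensheaf $\mathcal N\subset\mathbb R^0\fg_*\mathcal C$.

{\bf Step 2: $\Theta$ generates $\mathcal N$.} The sheaf $\mathcal N/t\mathcal N$ embeds in the sheaf of $\chi$-eigenforms on $Y$ that are annihilated by all $dg_i\wedge$. The latter sheaf is
\[
f_*\mathcal Hom(P,L_f)=f_*\cO_X(N).
\]
By (ii), it is generated by $\theta_0$. So $\Theta$ generates $\mathcal N$ near $b$, by Nakayama's lemma.

The invariant section $\Theta^m$ descends to $\ff_*\Sym^m\Omega^p_{\cX/\Delta}$. It has no annihilator in $\cO_\cB$. Indeed, if $u\Theta^m=0$, then $u|_B=0$, so $u=tu'$ with $u'\Theta^m=0$. Iterating gives $u=0$ by Krull's theorem. Thus $\Theta^m$ generates an invertible subsheaf of $\ff_*\Sym^m\Omega^p_{\cX/\Delta}$.

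{\bf Step 3: gluing.} Two generators of $H$ differ by a unit, which locally has an $m$-th root. So the corresponding covers $Y$, and hence the covers $\cY$, are equivariantly isomorphic locally over $B$. The sheaf $\mathcal N$ does not depend on the embedding of $\mathcal V$. By Step 2, the stalk of $\cO_\cB\cdot\Theta^m$ at each point of $B$ is therefore independent of all choices.

Since $B$ is compact, these subsheaves glue to an invertible sheaf
\[
\mathcal H\subset\ff_*\Sym^m\Omega^p_{\cX/\Delta}
\]
near $B$. As $\Theta^m|_X=s(\eta)$, this extends $(H,s)$. For small $t$, the form $\Theta|_{X_t}$ is nonzero and $f_t$ has generic rank $p$. Hence $L_{f_t}$ is invertible, and $\Theta|_{X_t}$ is a multivalued section of it. This proves (1).

If $H$ is ample, so is $H_t$ for small $t$. Then $\kappa(L_{f_t})\geq\kappa(f_t^*H_t)=p$. Since $X_t$ is K\"ahler for small $t$, (2) follows from Theorem \ref{thm-Bog}.
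\end{proof}

\section{Special deformations of a non-special threefold}\label{sec-counter}
The construction rests on the elementary degeneration
\begin{equation}\label{eq-model}
w(w+t)^2\ \rightsquigarrow\ w^3 ,
\end{equation}
in which a reduced component and a double component of a fiber merge. We first realize it in a family of ruled surfaces. We then double the reduced components that survive at $t=0$, by passing to elliptic threefolds.

\subsection{A family of ruled surfaces}
Let $(x,y)$ be affine coordinates on $\PP^1\times\PP^1$, and let $c_1,\dots,c_6$ be the roots of $x^6-1$. In $\PP^1\times\PP^1\times\Delta$, the divisor $\mathcal C_i=\{x=c_i\}$ is a copy of $\PP^1\times\Delta$. For each $i$, blow up successively the four sections
\[
\{y=0\},\quad\{y=0\},\quad\{y=t\},\quad\{y=t\}
\]
of the strict transform of $\mathcal C_i$. This strict transform remains isomorphic to $\PP^1\times\Delta$, and we still call it $\mathcal C_i$. Each center is a section of a smooth family of surfaces. So we obtain a smooth projective family $\cS\to\Delta$, with rulings $\rho_t:S_t\to\PP^1$ given by $x$.

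For a fixed $i$, which we omit, let $e_1,\dots,e_4$ be the total transforms of the exceptional divisors. On $S_t$, let $E_1,\dots,E_4$ be the irreducible exceptional curves. For all $t$,
\[
\rho_t^*c=C+e_1+e_2+e_3+e_4,\qquad e_1=E_1+e_2,\qquad e_3=E_3+e_4,\qquad e_4=E_4 .
\]
For $t\neq0$ we have $e_2=E_2$. For $t=0$ the third center is $C\cap E_2$, so $e_2=E_2+e_3$. Therefore
\begin{equation}\label{eq-fibers}
\rho_t^*c=\begin{cases}
C+E_1+2E_2+\phantom{3}E_3+2E_4,& t\neq0,\\
C+E_1+2E_2+3E_3+4E_4,& t=0 .
\end{cases}
\end{equation}
All other fibers of $\rho_t$ are smooth rational curves.

The second blow-up separates $\mathcal C_i$ from the strict transform $\mathcal E_{1,i}$ of the first exceptional divisor, and the later centers do not meet $\mathcal E_{1,i}$. Hence
\[
\cD_1=\sum_{i=1}^6(\mathcal C_i+\mathcal E_{1,i})
\]
is smooth over $\Delta$.

\begin{lemma}\label{lem-branch}
After shrinking $\Delta$, there are divisors $\cD_2,\cD_3$ on $\cS$, smooth over $\Delta$, and a line bundle $\mathcal M$ such that:
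\begin{enumerate}
\item $\cO(\cD_1+\cD_2)\cong\cO(\cD_1+\cD_3)\cong\mathcal M^{\otimes2}$;
\item on each $S_t$, the curves $D_2,D_3$ are irreducible, meet transversally, are disjoint from $D_1$, and have degree $6$ over $\PP^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the ideals
\[
I_1=(x^6-1,\ y^2),\qquad I_2=\big(x^6-1,\ y^2(y-t)^2\big)
\]
on $\PP^1\times\PP^1\times\Delta$. The sheaves $I_1\otimes\cO(6,2)$ and $I_2\otimes\cO(6,4)$ are globally generated.

Blowing up $\{x'=0,\ y=a\}$ turns an ideal $(x',(y-a)q)$ into the ideal of the exceptional divisor times $(x'',q)$. Here $x''$ is an equation of the strict transform of $\{x'=0\}$. Applying this repeatedly, we find
\[
I_1\cO_\cS=\cO\Big(-\sum(e_1+e_2)\Big),\qquad I_2\cO_\cS=\cO\Big(-\sum(e_1+e_2+e_3+e_4)\Big),
\]
where $\sum$ runs over $i$. Consequently the class
\[
\mathcal R=\cO(12,6)-\sum(2e_1+2e_2+e_3+e_4)
\]
is globally generated. On each fiber,
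\[
R\cdot C=6-6=0,\qquad R\cdot E_1=2-2=0,\qquad R^2=144-60>0 .
\]
By Bertini's theorem, two general members $\cD_2,\cD_3$ of $|\mathcal R|$ satisfy (2) on $S_0$, hence on $S_t$ for small $t$. Finally,
\[
\cD_1\sim\cO(6,0)-\sum(2e_2+e_3+e_4),
\]
so (1) holds with $\mathcal M=\cO(9,3)-\sum(e_1+2e_2+e_3+e_4)$.
\end{proof}

\subsection{A family of elliptic threefolds}
\begin{lemma}\label{lem-elliptic}
There is a smooth projective family of threefolds $\cX\to\Delta$ and a morphism $h:\cX\to\cS$ over $\Delta$ such that, for every $t$:
\begin{enumerate}
\item $h_t$ has connected one-dimensional fibers, and is a smooth elliptic fibration outside $D_1\cup D_2\cup D_3$;
\item the divisor $h_t^*D_1$ is divisible by $2$;
\item $h_t$ has a local holomorphic section near a general point of every irreducible curve not contained in $D_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma_j$ be a section defining $\cD_j$. By Lemma \ref{lem-branch}(1), we can form the normalization $\widetilde\cS$ of the cover
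\[
u^2=\sigma_1\sigma_2,\qquad v^2=\sigma_1\sigma_3 .
\]
Its group is $G=\{1,\gamma_1,\gamma_2,\gamma_3\}$, where $\gamma_2$ changes the sign of $u$, $\gamma_3$ changes the sign of $v$, and $\gamma_1=\gamma_2\gamma_3$.

Near $\cD_1$, the sections $\sigma_2,\sigma_3$ are units. So $\widetilde\cS$ is locally a disjoint union of two double covers branched along $\cD_1$, with inertia group $\langle\gamma_1\rangle$. Away from $\cD_1$, the section $\sigma_1$ is a unit, and $\cD_2,\cD_3$ are transversal. It follows that $\widetilde\cS\to\Delta$ is smooth, and that the fixed loci of $\gamma_2$ and $\gamma_3$ are smooth relative divisors lying over $\cD_2$ and $\cD_3$.

Let $T$ be an elliptic curve and $\tau\in T$ a point of order $2$. Let $G$ act on $T$ by
\[
\gamma_1z=z+\tau,\qquad \gamma_2z=-z,\qquad \gamma_3z=-z+\tau ,
\]
and diagonally on $\widetilde\cS\times T$. There $\gamma_1$ has no fixed points, so $\Fix(\gamma_2)$ and $\Fix(\gamma_3)$ are disjoint. Both are smooth over $\Delta$ and of codimension two.

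Let $\mathcal W$ be the blow-up of $\Fix(\gamma_2)\sqcup\Fix(\gamma_3)$, and put $\cX=\mathcal W/G$. Near a point of $\Fix(\gamma_2)$ there are coordinates in which $\gamma_2$ acts by $(u,v',z,t)\mapsto(-u,v',-z,t)$. Then
\begin{equation}\label{eq-charts}
(u^2,\ z/u,\ v',\ t)\qquad\text{and}\qquad(z^2,\ u/z,\ v',\ t)
\end{equation}
are charts on $\cX$. The same holds for $\gamma_3$, and $G$ acts freely elsewhere. Hence $\cX\to\Delta$ is smooth. It is projective, since it is obtained from $\cS\times T$ by a finite cover, a blow-up and a finite quotient.

Let $h:\cX\to\widetilde\cS/G=\cS$ be the induced map. Its general fiber is $T$. The centers of the blow-up are finite over $\cS$, so all fibers are curves, and (1) follows. Over a neighborhood of $\cD_1$ the map $\mathcal W\to\cX$ is \'etale, and $\sigma_1$ pulls back to $u^2$ times a unit. This gives (2).

Over a point of $D_2\setminus D_3$, the first chart in \eqref{eq-charts} writes $h_t$ as the projection to the coordinates $(u^2,v')$ of $S_t$. So $h_t$ has a local section there. The case of $D_3$ is symmetric, and for the remaining curves (3) follows from (1).
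\end{proof}

\subsection{The second main theorem}
Put $f_t=\rho_t\circ h_t:X_t\to\PP^1$.
\begin{theorem}\label{thm-second}
The threefolds $X_t$ are simply connected. Moreover:
\begin{enumerate}
\item $f_0$ is of general type;
\item for $t\neq0$, the threefold $X_t$ has no Bogomolov sheaf.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) By \eqref{eq-fibers} and Lemma \ref{lem-elliptic}(2), every component of $f_0^*c_i$ has multiplicity at least $2$. The quadratic differentials
\begin{equation}\label{eq-quadratic}
\frac{a(x)\,dx^2}{x^6-1},\qquad \deg a\leq2,
\end{equation}
have at most simple poles at the $c_i$ and are regular elsewhere on $\PP^1$. By \eqref{eq-orders}, they pull back to holomorphic sections of $L_{f_0}^{\otimes2}$. Thus $h^0(X_0,L_{f_0}^{\otimes2})\geq3$, and $\kappa(L_{f_0})=1$.

(2) Fix $t\neq0$ and drop it from the notation. We first show that
\begin{equation}\label{eq-vanishing}
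H^0\big(S\setminus D_1,\ \Sym^m\Omega_S^p\big)=0\qquad(m\geq1,\ p=1,2).
\end{equation}
Let $\omega$ be a section. Over $B^\circ=\PP^1\setminus\{c_1,\dots,c_6\}$, the surface $S$ is $B^\circ\times\PP^1$ and does not meet $D_1$. On a fiber of $\rho$ over $B^\circ$, we have $\Omega^1_S=\cO\cdot dx\oplus\cO(-2)$ and $\Omega^2_S=\cO(-2)$. So $\omega=0$ if $p=2$.

If $p=1$, then $\omega=\rho^*q$ for a holomorphic $m$-differential $q$ on $B^\circ$. By \eqref{eq-fibers}, the curve $E_3$ is a reduced component of $\rho^*c_i$, and it is not contained in $D_1$. Hence $\rho$ has a local section at $c_i$ with values in $S\setminus D_1$. Pulling back $\omega$ by this section shows that $q$ is holomorphic at $c_i$. Thus $q\in H^0(\PP^1,K_{\PP^1}^{\otimes m})=0$, which proves \eqref{eq-vanishing}.

Now suppose that $L\subset\Omega^p_X$ is a Bogomolov sheaf. We may assume that it is saturated. Choose $s_0,\dots,s_p\in H^0(X,L^{\otimes m})$ as in Theorem \ref{thm-Bog}.

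On a general fiber $T$ of $h$, the bundle $\Omega^1_X|_T$ is an extension of trivial bundles. So $\Omega^p_X|_T$ has a filtration with trivial quotients, and $\deg L|_T\leq0$. Hence $h^0(T,L^{\otimes m}|_T)\leq1$, and the functions $s_j/s_0$ are constant on $T$. They are therefore pulled back from $S$. By Theorem \ref{thm-Bog}, $p\leq2$, and over a dense Zariski open set $S^\circ$ we have $L=h^*M$ for a line subbundle $M\subset\Omega^p_{S^\circ}$.

The fibers of $h$ are compact and connected, so $s_0=h^*\omega$ for a nonzero $\omega\in H^0(S^\circ,\Sym^m\Omega^p_S)$. If $\lambda$ is any local section of $h$, then $\lambda^*s_0$ is a holomorphic extension of $\omega$. By Lemma \ref{lem-elliptic}(3), $\omega$ extends across a general point of every curve not contained in $D_1$. By Hartogs' theorem it extends to $S\setminus D_1$. This contradicts \eqref{eq-vanishing}.

It remains to compute $\pi_1$. The $X_t$ are diffeomorphic, so we keep $t\neq0$. We use Nori's lemma \cite[Lem.\,1.5]{Nor83}: if a fibration of a projective manifold over $\PP^1$ has a reduced component in every fiber, then $\pi_1$ of a general fiber surjects onto $\pi_1$ of the total space.

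By \eqref{eq-fibers} and Lemma \ref{lem-elliptic}(3), this applies to $f$. It also applies to a general fiber $\Sigma$ of $f$, which is an elliptic surface over a line $\Gamma\subset S\setminus D_1$. Over a point of $\Gamma\cap D_2$, the fiber of $\Sigma$ is the rational curve $T/\langle\gamma_2\rangle$ with four exceptional curves attached. This tree of rational curves has a simply connected neighborhood, which contains smooth fibers. Hence $\pi_1(\Sigma)=1$, and so $\pi_1(X)=1$.
\end{proof}

\begin{corollary}\label{coro-alldim}
Specialness of compact K\"ahler manifolds of dimension $n$ is a deformation invariant if and only if $n\leq2$. For every $n\geq3$, neither specialness nor the dimension of the core is constant in smooth projective families.
\end{corollary}
\begin{proof}
The case $n\leq2$ is in \cite[\S3]{Cam04}. For $n\geq3$, take the family $X_t\times\PP^{n-3}$. Products of special manifolds are special \cite{Cam04}, so the fibers with $t\neq0$ are special. The Bogomolov sheaf of $X_0$ pulls back to the central fiber, whose core is therefore not constant.
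\end{proof}

\begin{remark}
The same argument gives a two-dimensional counterexample for open manifolds. On $S_0$, the differentials \eqref{eq-quadratic} pull back to sections of $\Sym^2\Omega^1_{S_0}(\log D_1)$. For $t\neq0$, there is no logarithmic Bogomolov sheaf on $(S_t,D_1)$, by \eqref{eq-vanishing}.
\end{remark}

\section{Examples}
We now test hypotheses (i) and (ii) of Theorem \ref{thm-first} in three situations.

\subsection{Cases where the conditions hold}
\begin{example}[Fibrations over curves]\label{ex-curves}
Let $B$ be a curve. For $f^*c=\sum_jn_jX_j$, put $n_c=\gcd_jn_j$, and let
\[
H=m\Big(K_B+\sum_c\big(1-\tfrac1{n_c}\big)c\Big)
\]
with $m$ divisible by all $n_c$. By \eqref{eq-orders}, the natural map $f^*H\to L_f^{\otimes m}$ has zero divisor $mN$, where
\[
N=\sum_{c,j}\Big(\frac{n_j}{n_c}-1\Big)X_j .
\]
This divisor is integral and contains no fiber $f^*c$. So (i) and (ii) hold, and the part of $L_f$ given by greatest common divisors always extends.
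\end{example}

\begin{example}[Canonical bases]
Let $B$ have Gorenstein canonical singularities and ample $K_B$. Local generators of $K_B$ are holomorphic on a resolution of $B$, so they pull back to holomorphic forms on $X$. This gives $s:f^*K_B\to L_f$, and (i) holds with $m=1$.

The zero divisor $N$ does not dominate $B$. A component that dominates a prime divisor of $B$ with multiplicity $n_j$ has coefficient $n_j-1$ in $N$. So a local section of $f_*\cO_X(N)$ is a meromorphic function on $B$ without poles in codimension one, and (ii) follows from normality. Thus every small deformation of $f$ is of general type.
\end{example}

\subsection{A case where divisibility fails}
\begin{example}\label{ex-sharp}
In the family of Section \ref{sec-counter}, take $m=2$ and the ample line bundle $H=2K_{\PP^1}+\sum_ic_i$. The curves $D_2,D_3$ are horizontal, so $h_0$ pulls back every fiber component outside $D_1$ to a reduced divisor. By \eqref{eq-orders} and \eqref{eq-fibers}, the zero divisor of $f_0^*H\to L_{f_0}^{\otimes2}$ is
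\[
Z=\sum_{i=1}^6\big(h_0^*E_{3,i}+2\,h_0^*E_{4,i}\big).
\]
It contains no fiber, so even $(f_0)_*\cO(Z)=\cO_{\PP^1}$. The fibration deforms, yet no $X_t$ with $t\neq0$ has a Bogomolov sheaf. Only the odd coefficient of $h_0^*E_{3,i}$ stands between this example and Theorem \ref{thm-first}.
\end{example}

The mechanism is visible in coordinates. Near a general point of $E_3$, with $w=y-t$, the function $x-c$ is a unit times $w(w+t)^2$, as in \eqref{eq-model}. The two-valued form $dx/\sqrt{x-c}$ has order $1/2$ along $\{w=0\}$ for $t=0$, and order $-1/2$ for $t\neq0$. On the double cover $\zeta^2=w$, these orders become $2$ and $0$. So the form stays holomorphic on the cover throughout the deformation. What it loses is the zero that made its square holomorphic on $X_0$.

\appendix
\section{Strictness of the twisted de Rham complex}\label{appendix}
We deduce Proposition \ref{prop-strict} from two results of Saito \cite[Th.\,5.3.1 and Th.\,5.4.3]{Sai88}:
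\begin{itemize}
\item on a complex manifold $Y$, the right $\mathcal D_Y$-module $\omega_Y$ with its trivial filtration underlies a polarizable Hodge module;
\item the filtered direct image of a polarizable Hodge module under a projective morphism is strict, that is, the cohomology sheaves of each filtration step inject into those of the whole complex.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop-strict}]
Up to a shift, the direct image of $\omega_Y$ under $g:Y\to U$ is $Rg_*$ of the relative Spencer complex $\Omega_Y^\bullet\otimes_{g^{-1}\cO_U}g^{-1}\mathcal D_U$. Its differential is
\[
\alpha\otimes Q\longmapsto d\alpha\otimes Q+\sum_idg_i\wedge\alpha\otimes\p_iQ ,
\]
where $\p_i$ are the coordinate vector fields on $U$. Writing $\xi_i$ for $\p_i$, this complex is $(\Omega_Y^\bullet[\xi],\nabla)$. Up to reindexing, its filtration is spanned by the $\Omega_Y^r\,\xi^I$ with $r-|I|\geq j$.

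Replacing holomorphic forms by their Dolbeault resolutions gives a filtered resolution by fine sheaves. Since $g$ is proper, $H^k(F^jK^\bullet)$ is the stalk at $b$ of the $k$-th direct image of the $j$-th filtration step. Strictness therefore says that
\[
H^{k+1}(F^jK^\bullet)\longrightarrow H^{k+1}(K^\bullet)
\]
is injective, which is the assertion.
\end{proof}

\end{document}
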